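# Sharp noise sensitivity of the longest increasing subsequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Resample $k$ of the $N$ points that define a uniform random permutation. We prove that the old and new lengths of the longest increasing subsequence are asymptotically independent if and only if $k/N^{5/6}\to\infty$. For Poissonian last passage percolation of size $n$ under noise $t$, we show that above the threshold the correlation of passage times is $(tn^{1/3})^{-1+o(1)}$ and the mean overlap of geodesics is $n(tn^{1/3})^{-2+o(1)}$. We deduce a law of fractional logarithms for the resampling dynamics.

## 1. Introduction

Let $L_N$ be the length of the longest increasing subsequence of a uniform permutation of size $N$. Then $(L_N-2\sqrt N)/N^{1/6}$ converges to the GUE Tracy–Widom law [BDJ]. How much must the permutation change before this fluctuation is forgotten?

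Baslingker, Basu, Bhattacharjee and Krishnapur [BBBK] showed that it takes $N^{5/6+o(1)}$ steps when new entries are appended at the end. They deduced a law of fractional logarithms, answering a question of Kalai; see [PZ, BCEHK] for the matrix version. Their proof uses the fact that the old and new optimal paths run through essentially disjoint regions. If entries are instead changed at random places, the two paths compete for almost the same points in the same region. This is the noise sensitivity problem, in the sense of Benjamini, Kalai and Schramm [BKS].

**The model.** Let $\omega$ be a rate-one Poisson process in the plane. Let $L(u,v)$ be the size of a longest increasing chain of $\omega$ in the open rectangle with corners $u<v$. Put $T=L(0,(n,n))$, and let $\gamma$ be a longest chain for $T$, chosen by any fixed measurable rule.

Starting from $\omega^0=\omega$, let points die at rate one and be born at rate one per unit area. This gives a stationary reversible process $\omega^t$. Write $F^t=F(\omega^t)$ and
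$$\chi=n^{-1/3}(T-2n),\qquad \tau=tn^{1/3}.$$

**Previous results.** Physicists predict a transition at $\tau\asymp1$; see for example [dSB].

- Building on Chatterjee [Ch], Ganguly and Hammond [GH] located the transition of the *geodesic overlap* in Brownian last passage percolation, up to a subpolynomial factor. Bhatia [Bh] removed that factor. See [ADS] for lattice models.
- *Passage times* are known to be stable for $\tau\ll1$ in those models. Their decorrelation for $\tau\gg1$ is stated as an open problem in [GGH, §1.1] and [Bh, §1, Question 4].
- The best decorrelation result I know of is due to Ahlberg, Hillairet and Toropova [AHT]. For geometric last passage percolation they prove decorrelation when $t\gg1/\log n$, and they expect the threshold to be $n^{-1/3}$.
- The directed landscape is a black noise [HP, GGH]. This does not locate the threshold.

We settle the problem in the Poissonian model and find the decay exponents. We make no claim about the Brownian or lattice models.

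**Theorem 1.** For every $\varepsilon>0$ there are $c,C>0$ such that, for all $n\ge1$ and $0\le t\le1$,
$$c(1+\tau)^{-1-\varepsilon}\le \operatorname{Corr}(T,T^t)\le C(1+\tau)^{-1+\varepsilon},$$
$$cn(1+\tau)^{-2-\varepsilon}\le \mathbb E|\gamma\cap\gamma^t|\le Cn(1+\tau)^{-2+\varepsilon}.$$
As $n\to\infty$, the pair $(\chi,\chi^t)$ converges to two independent Tracy–Widom variables if and only if $\tau\to\infty$.

**Theorem 2.** Generate a permutation from $N$ independent uniform points in a square. Resample $k\le N/2$ of the points, and let $L_N,L_N'$ be the old and new lengths. Put $\kappa=k/N^{5/6}$. The normalized lengths are asymptotically independent if and only if $\kappa\to\infty$. Moreover,
$$c_\varepsilon(1+\kappa)^{-1-\varepsilon}-CN^{-1/6}\le\operatorname{Corr}(L_N,L_N')\le C_\varepsilon(1+\kappa)^{-1+\varepsilon}.$$

**Theorem 3.** Let $\ell\to\infty$ with $\ell\le n^{1/3}$. Then, in probability,
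$$\frac{\max_{t\le \ell n^{-1/3}}\chi^t}{(\log\ell)^{2/3}}\to\Big(\frac34\Big)^{2/3},\qquad \frac{\min_{t\le \ell n^{-1/3}}\chi^t}{(\log\ell)^{1/3}}\to-12^{1/3}.$$

Over the time interval $[0,1]$, with $\log N=\log n^2$ in the denominators, the constants become $(1/8)^{2/3}$ and $-2^{1/3}$. These are the constants found in [BBBK] for Plancherel growth.

**Method.** The proof has three steps.

1. If two perturbed geodesics visit a common block of height at most about $t^{-3}$, then on average they overlap substantially there (§5). So the low-frequency part of the spectral sample of $T$ meets few blocks.
2. The low-frequency spectral sample rarely has a point that is isolated across a long range of scales. It must therefore branch repeatedly. Together with step 1, this shows that it has small mass (§6).
3. The resulting slow decorrelation, applied in many disjoint strips, improves itself to the sharp exponent (§7).

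The spectral viewpoint comes from Garban, Pete and Schramm [GPS]. Multiplying dynamical arm estimates across scales is in the spirit of [TV]. The random walk comparison in §4 follows [BBS], and block resampling appears in [HP, GGH]. The observation that a fixed noise is increasingly subcritical at finer scales is used in [Bh].

## 2. Conventions and quoted results

Throughout, $M$ is a large parameter and
$$\Lambda=\log M,\qquad K=\exp(\Lambda^{1/3}).$$
We write $\mathsf{neg}$ for a quantity that is $O(M^{-A})$ for every $A$, uniformly in the other parameters. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $\mathsf{neg}$. Any conditional probability of that complement then has $L^2$ norm $\mathsf{neg}$. We will take $M$ to be a power of $\tau$, so it may be much smaller than $n$. Unlabelled norms are $L^2$ norms.

The *height* of a point $p$ is $p_2$, and $\xi(p)=p_1-p_2$. Put
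$$W(y,w)=\{p:p_2=y,\ |\xi(p)|\le w\}.$$
We identify $z\in\mathbb R$ with $(z,0)$. A *geodesic* from $u$ to $v$ is a continuous strictly increasing curve from $u$ to $v$ through a longest chain. Subcurves of geodesics are geodesics. The dynamics is invariant under translations, rotation by $\pi$, and the maps $(x,y)\mapsto(x/\alpha,\alpha y)$.

**(F1) One-point estimates.** Let $L$ be the passage time of a rectangle of area $a\ge1$, and let $X=(L-2\sqrt a)/a^{1/6}$. Then $\operatorname{Var}X\asymp1$ and $\|X\|_4\le C$, and $X$ converges to the Tracy–Widom law as $a\to\infty$ [BDJ]. As $x\to\infty$ with $x\le a^{1/4}$,
$$\mathbb P(X\ge x)=e^{-(4/3+o(1))x^{3/2}},\qquad \mathbb P(X\le -x)=e^{-(1/12+o(1))x^3}.$$
These tails are from [LM, LMR]; see [BBBK, §3.1]. Counting chains gives $\mathbb P(L\ge j)\le a^j/j!^2$, so $\|L\|_q\le Cq\sqrt a$.

**(F2) Hammersley's process.** A particle configuration at height $y$, with left-continuous counting function $h$, evolves at height $y'>y$ to
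$$h'(z)=\sup_{x<z}\{h(x)+L((x,y),(z,y'))\}.\tag{1}$$
The Poisson law of density $a$ is invariant. Under it, $h'(z)-h(z)$ is Poisson with mean $(y'-y)/a$ [AD, CG].

For $a<b$, take a stationary M/M/1 queue with arrival rate $a$ and service rate $b$, whose time runs from right to left (the direction of the particle jumps). Let $\eta^+$ be its potential service times and $\eta^-\subset\eta^+$ its departure times. The law of $(\eta^-,\eta^+)$ is invariant when both evolve in the same $\omega$ [FM].

By Burke's theorem, the following are independent: the Poisson process $\eta^-$ on $(0,\infty)$, the Poisson process $\eta^+$ on $(-\infty,0)$, and the queue length at $0$. The queue length is geometric with ratio $a/b$.

**(F3) Poisson chaos** [LP, Chapters 4, 18 and 20]. Put $P_tF=\mathbb E[F^t\mid\omega]$ and $D_pF=F(\omega\cup\{p\})-F(\omega)$. Let $E_U$ integrate out the configuration in a region $U$. The operators $P_t$ and $E_U$ are commuting, positivity-preserving contractions.

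If $F$ has chaos kernels $f_j$, its *spectral measure* $\mu_F=\sum_{j\ge1}j!f_j^2\,dp_1\cdots dp_j$ lives on nonempty finite sets $S$. The operator $P_t$ multiplies the kernels by $e^{-t|S|}$, and $E_U$ multiplies them by $\mathbf 1\{S\cap U=\emptyset\}$. The function
$$\mathcal I_F(s)=\int\|P_sD_pF\|^2dp$$
is nonincreasing, and
$$\operatorname{Cov}(F,F^t)=\operatorname{Var}(P_{t/2}F)=\int e^{-t|S|}d\mu_F=\int_t^\infty e^{-s}\mathcal I_F(s/2)\,ds.\tag{2}$$
The Mecke formula gives
$$e^{-t}\mathcal I_F(t/2)=\mathbb E\sum_{p\in\omega\cap\omega^t}\big(F(\omega)-F(\omega\setminus p)\big)\big(F(\omega^t)-F(\omega^t\setminus p)\big).\tag{3}$$
Two consequences of (2) are
$$\mathcal I_T(s)\le Cn^{2/3}/s\qquad(0<s\le1),\tag{4}$$
$$|D_pF|\le D_pF'\text{ for all }p\quad\Longrightarrow\quad \operatorname{Var}(P_tF)\le\operatorname{Var}(P_tF').\tag{5}$$

## 3. Regularity

The estimates in this section are of a standard kind. We prove them because we need errors that depend only on $M$.

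**Lemma 1.** Let $R\ge\Lambda^{50}$, $\Lambda\le B\le\Lambda^{10}$, $w=BR^{2/3}$ and $\delta=4w/R$. Start the pair of (F2), with densities $1\mp\delta$, at height $-R$, independently of the environment. Let $\eta^\mp$ be its state at height $0$. Then w.o.p.
$$\eta^-[z,z')\le h(z')-h(z)\le\eta^+[z,z')\qquad(-w/2\le z<z'\le w/2),$$
simultaneously for all $h=L(u,\cdot)$ with $u\in W(-R,w)$. The same holds w.o.p. when $h$ is the counting function at height $0$ of a given stationary process of density one, started at or below height $-R$.

*Proof.* Fix a density $a\in[1-\delta,1+\delta]$ and a point $z$. We claim that w.o.p. every maximizer $x$ in (1), from height $-R$ to height $0$, satisfies
$$|z-x-R/a^2|<w/2.\tag{6}$$

We use the method of [EJS]. Put $x_0=z-X$ with $X>0$. Let $Z(a,b)$ be the value at $z$ when the initial counting function vanishes at $x_0$ and has density $a$ to its right and $b$ to its left. Changing the density on $[x_0,z]$ from $a$ to $b$ and using (F2) gives
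$$\log\mathbb E(b/a)^{Z(a,b)}=(b-a)\big(X+R/(ab)\big).$$

Couple the densities monotonically. Then $Z(a,b)$ is the maximum of a supremum over $x\ge x_0$, which increases with $a$, and a supremum over $x\le x_0$, which decreases with $b$. Therefore:

- if $Z(a,a)$ has a maximizer $x\ge x_0$ and $\theta>1$, then $Z(\theta a,\theta^2a)=Z(\theta a,a)$;
- if it has a maximizer $x\le x_0$ and $\theta<1$, then $Z(a,\theta a)=Z(\theta^2a,\theta a)$.

Since $\mathbb P(Z=Z')^2\le\mathbb E\theta^Z\,\mathbb E\theta^{-Z'}$, these two events have probability at most
$$\exp\{\pm\tfrac12(\theta-1)^2(aX-R/(a\theta^2))\},$$
respectively. With $X=R/a^2\mp w/2$ and $\theta=1\pm w/(8R)$, both bounds are at most $e^{-cB^3}$. This proves (6).

By path crossing, $L(u,z')-L(u,z)$ is nondecreasing as $u$ moves right. So (6) at $z=\pm w/2$ places all maximizers, for all $|z|\le w/2$, within distance $w$ of $-R/a^2$. They lie to the left of $W(-R,w)$ for $a=1-\delta$, inside it for $a=1$, and to its right for $a=1+\delta$.

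Finally, if $u,u'$ are maximizers for $z<z'$, then
$$L(u,z')-L(u,z)\le h(z')-h(z)\le L(u',z')-L(u',z).$$
The monotonicity in $u$ now gives the lemma. ∎

Rotation by $\pi$ gives a pair $\zeta^-\subset\zeta^+$, independent of $\eta^\pm$, that bounds the decrements of $L(\cdot,v)$ for $v\in W(R,w)$. Write $\tilde L(u,v)=L(u,v)-|v-u|_1$.

**Lemma 2.** Let $\Lambda^{100}\le\rho\le R\le M^2\rho$. Each of the following holds w.o.p.

**(a)** For all $u,u'\in W(0,\Lambda^9R^{2/3})$ and $v,v'\in W(R,\Lambda^9R^{2/3})$ with $|u-u'|,|v-v'|\le\Lambda^9\rho^{2/3}$,
$$|\tilde L(u,v)-\tilde L(u',v')|\le\Lambda^{20}\rho^{1/3}.$$

**(b)** Fix $d\ge\Lambda^{51}$. For all $u,v$ at heights $0,d$ with $\min(|\xi(u)|,|\xi(v)|)\le Md^{2/3}$ and $v_1-u_1=d+xd^{2/3}\in[d/100,3d]$,
$$\big|L(u,v)-2\sqrt{d(v_1-u_1)}\big|\le\log^2(M+|x|)\,d^{1/3}.$$

**(c)** Fix $B\in[\Lambda,\Lambda^8]$. Any two points $p,q$ on any geodesic from $W(0,BR^{2/3})$ to $W(R,BR^{2/3})$ satisfy
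$$|\xi(p)-\xi(q)|\le CB\max(\rho,|p_2-q_2|)^{2/3}.$$

**(d)** Fix $u\in W(0,\Lambda^8R^{2/3})$, $v\in W(R,\Lambda^8R^{2/3})$, and a region $V$ inside a horizontal strip of height $2\rho$. Resampling $V$ changes $L=L(u,v)$ by at most $\Lambda^3\rho^{1/3}$, and $|L-E_VL|\le2\Lambda^3\rho^{1/3}$.

In (d), the change restricted to the exceptional event has $L^2$ norm $\rho^{1/3}\mathsf{neg}$.

*Proof.* (a) Apply Lemma 1 with $B=\Lambda^{10}$ at each end. On polynomially many intervals of length $l=\Lambda^9\rho^{2/3}$, the comparison processes deviate from slope one by at most $\delta l+\Lambda\sqrt l$, w.o.p.

(b) Divide both lines into cells of length $d^{2/3}$. For each relevant pair of cells, use an area-preserving scaling to make the displacement between their centres diagonal. Apply (F1) to the centres, and the argument of (a) with $B=\Lambda$ inside the cells. The error is $O(\Lambda d^{1/3})$ w.o.p. Do this with $M+|x|$ in place of $M$, where $x$ refers to the centres. The failure probabilities then sum to $\mathsf{neg}$.

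(c) For each $d=2^{-j}R\ge\rho^{2/3}/2$, apply (b) to every dyadic height interval of length $d$, with parameter $M_d=MR/d$. This is allowed, since $\Lambda_d:=\log M_d\le3\Lambda+\log\rho$. The total failure probability is $\mathsf{neg}$.

Let $\Delta_d$ be the largest change of $\xi$ along the geodesic across such an interval. We prove $\Delta_d\le C(B+\Lambda_d)d^{2/3}$ by descending induction on $d$. Given this at larger scales, the geodesic crosses an interval of length $2d$ with horizontal displacement $2\alpha d$, where $\alpha=1+o(1)$. At both ends, $|\xi|\le CBR^{2/3}$.

Let the displacements in the two halves be $\alpha d\pm yd^{2/3}$. If one of them were below $d/100$, then (b) and monotonicity would bound the weight by $(0.2+2\sqrt2+o(1))d$. But the weight is $(4+o(1))d$. So (b) applies to both halves, and strict concavity of the square root gives $y^2\le C\log^2(2M_d+|y|)$. Thus $|y|\le C\Lambda_d$, and
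$$\Delta_d\le\Delta_{2d}/2+C\Lambda_dd^{2/3}.$$
Since $2^{2/3}<2$, the induction closes. Summing over dyadic intervals proves (c); at the finest scale, use the monotonicity of the curve.

(d) The relevant part of $V$ lies in a strip of height $\min(2\rho,R)$ between heights $0$ and $R$. By (c), the geodesics of both environments cross this strip between points to which (b) applies, with parameter $M^2$. Replacing that part of each geodesic by the optimal one in the other environment gives the first bound. Hölder's inequality and the fourth moment in (F1) give the $L^2$ statement. Averaging over the resampling gives the bound on $L-E_VL$. ∎

**Lemma 3.** For a passage time $L$ of area $a\ge1$ and any $s\geq0$, w.o.p.
$$\sup_{t\le s}|L^t-L|\le\Lambda^3(1+s^{1/2}a^{1/4}).$$
If $\rho,R$ are as in Lemma 2 and $sR\le\rho^{2/3}$, then w.o.p., for all $u,v$ in the windows of Lemma 2(a),
$$|L^s(u,v)-L(u,v)|\le\Lambda^{21}\rho^{1/3}.\tag{7}$$

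*Proof.* We use the forward–backward decomposition of [LZ]. Let $X$ be the Dynkin martingale of $L^t$, and $\hat X$ that of its time reversal on $[0,s]$. By reversibility the drift terms cancel:
$$2(L^t-L^0)=X_t-(\hat X_s-\hat X_{s-t}).$$

All jumps have size one, so $[X]_s$ is the number of jumps. By reversibility, the number of upward jumps has the same law as the number $J$ of downward jumps. Downward jumps occur at rate at most $L^t$. For $q\geq2$, the Burkholder–Davis–Gundy inequality gives
$$\|J\|_q\le Csq\sqrt a+Cq\|J\|_q^{1/2}.$$
Hence $\|J\|_q\le C(q^2+sq\sqrt a)$. The same inequality then gives
$$\big\|\sup_{t\le s}|X_t|\big\|_q\le Cq^2(1+s^{1/2}a^{1/4}).$$
Markov's inequality with $q=\Lambda$ proves the first claim.

For (7), apply the first claim on a mesh of spacing $\rho^{2/3}$, and use Lemma 2(a) in both environments. ∎

## 4. Arm estimates

**Lemma 4.** There is $c_0>0$ with the following property. Let $X$ be the centred difference of two independent Poisson processes with rates in $[1/2,2]$. Let $f$ be continuous and nondecreasing, with $f(0)\ge1$ and $\int_0^l z^{-1/2}df(z)\le c_0$. Then
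$$\mathbb P(X\le f\text{ on }[0,l])\le Cf(0)/\sqrt l.$$

*Proof.* Let $\sigma$ be the first time that $X>f$, and put $g=\sup_{x\le l}\sqrt x\,\mathbb P(\sigma>x)$. The variable $1+f(\sigma\wedge x)-X(\sigma\wedge x)$ is nonnegative. On $\{\sigma>x\}$ it is at least $(-X(x))_+$. For $1\le x\le l$, the Harris inequality and optional stopping give
$$c\sqrt x\,\mathbb P(\sigma>x)\le\mathbb E[(-X(x))_+;\sigma>x]\le1+\mathbb Ef(\sigma\wedge x)\le2f(0)+c_0g.$$
Take $c_0=c/2$. ∎

For the rest of this section, let $\Lambda^{100}\le\rho\le R\le M\rho$ and $W^\pm=W(\pm R,\Lambda^4R^{2/3})$. Let $\eta^\pm,\zeta^\pm$ come from Lemma 1 with $B=\Lambda^4$. Put
$$H_{u,v}(z)=L(u,z)+L(z,v).$$
Define two events:

- $\mathcal A$: for some $u\in W^-$ and $v\in W^+$, we have $H_{u,v}(z)\le H_{u,v}(0)+\Lambda^{22}\rho^{1/3}$ for all $|z|\le R^{2/3}$.
- $\mathcal N$: on $[-2\rho^{2/3},2\rho^{2/3}]$, either $\eta^+\ne\eta^-$ or $\zeta^+\ne\zeta^-$.

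**Lemma 5.** We have $\mathbb P(\mathcal A)\le\Lambda^C(\rho/R)^{2/3}$ and $\mathbb P(\mathcal A\cap\mathcal N)\le\Lambda^C\rho/R$.

*Proof.* By Lemma 1, w.o.p. $\mathcal A$ forces both walks
$$\eta^-[0,z)-\zeta^+(0,z],\qquad \zeta^-(-z,0]-\eta^+[-z,0)$$
to stay below $\lambda=\Lambda^{22}\rho^{1/3}$ for $0\le z\le R^{2/3}$. By (F2), the walks are independent of each other and of the two queue lengths at $0$. Each has drift $-2\delta$. Apply Lemma 4 with $f(z)=\lambda+2\delta z$ and $l=c\delta^{-2}$. Both walks stay below $\lambda$ with probability at most $C\lambda^2\delta^2\le\Lambda^C(\rho/R)^{2/3}$.

On $\mathcal N$, one of the queues is empty somewhere in $[-2\rho^{2/3},2\rho^{2/3}]$. Its length at $0$ is then at most the oscillation of arrivals minus services on that interval. W.o.p. this oscillation is at most $\Lambda^5\rho^{1/3}$. A queue length is that small with probability at most $C\delta\Lambda^5\rho^{1/3}\le\Lambda^C(\rho/R)^{1/3}$. Independence gives the second bound. Errors of size $\mathsf{neg}$ are absorbed because $\rho/R\ge1/M$. ∎

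We next construct a version of the arm event that is exactly independent across scales.

**Lemma 6.** There is a function $\psi=\psi_{\rho,R}(\omega)\in[0,1]$, depending only on the configuration in $\{\rho<|y|\le R\}$, with the following properties.

**(i)** $\mathbb E\psi\le\Lambda^C(\rho/R)^{2/3}$.

**(ii)** Fix $s\ge0$ with $sR\le\rho^{2/3}$. W.o.p., if an $\omega^s$-geodesic from $W^-$ to $W^+$ meets $W(0,\Lambda^4\rho^{2/3})$, then $\psi(\omega)=1$.

**(iii)** There is a family $\mathcal F$ of at most $\Lambda^C(R/\rho)^{4/3}$ passage times, with areas in $[R^2/2,5R^2]$, such that for all $t$,
$$\operatorname{Var}(P_t\psi)^{1/2}\le\rho^{-1/3}\sum_{L\in\mathcal F}\operatorname{Var}(P_tL)^{1/2}.$$

*Proof.* Let $u,v$ range over meshes of spacing $\rho^{2/3}$ in $W^-,W^+$. Let $\mathcal F$ consist of all the $L(u,v)$, $L(u,0)$ and $L(0,v)$. With $V=\{|y|\le\rho\}$, set
$$\Delta=\min_{u,v}E_V[L(u,v)-L(u,0)-L(0,v)],\qquad \psi=\min\Big\{1,\Big(2-\frac{\Delta}{\Lambda^{21}\rho^{1/3}}\Big)_+\Big\}.$$

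By Lemma 2(d), w.o.p. removing $E_V$ changes each bracket by at most $6\Lambda^3\rho^{1/3}$. Also $H_{u,v}\le L(u,v)$. So w.o.p. $\psi>0$ implies $\mathcal A$, and Lemma 5 gives (i).

For (ii), let the geodesic run from $u'$ to $v'$ through $z\in W(0,\Lambda^4\rho^{2/3})$. Then $L^s(u',v')-L^s(u',z)-L^s(z,v')=0$. Move $u',v'$ to the meshes and $z$ to $0$. The linear centrings cancel, so by Lemma 2(a) this costs at most $3\Lambda^{20}\rho^{1/3}$. Passing to $\omega$ by Lemma 3, and inserting $E_V$, costs $O(\Lambda^3\rho^{1/3})$. Hence $\Delta\le\Lambda^{21}\rho^{1/3}$.

Finally, $|D_p\psi|\le\rho^{-1/3}\sum_{L\in\mathcal F}D_pE_VL$. So (5) gives (iii). ∎

## 5. From coarse overlap to true overlap

We first show that $\omega$ determines a small set that usually contains every crossing of a given line by a perturbed geodesic. Its size is bounded in terms of $M$ alone, however large the spatial scale.

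**Proposition 7.** Let $r\ge K$, $0\le s\le r^{-1/3}/K$ and $J=[-r^{2/3},r^{2/3}]$. Let $\mathcal Z(\omega)$ be the set of points of $J$ that lie on a geodesic from $W(-r,\Lambda^3r^{2/3})$ to $W(r,\Lambda^3r^{2/3})$. There is a measurable random set $G(\omega)\subset J$, depending only on the strip $\{|y|\le r\}$, with Lebesgue measure $|G|\le K$ and
$$\mathbb P\big(\mathcal Z(\omega^s)\not\subset G(\omega)\big)=o(1)$$
as $M\to\infty$, uniformly in $r$ and $s$.

*Proof.* **Scales.** Let $d$ run through $r,r/2,r/4,\dots,d_0$, where $r^{1/10}/2<d_0\le r^{1/10}$. At scale $d$ we use the preceding lemmas with parameter $M_d=Mr/d$ and $\Lambda_d=\log M_d$. Put
$$\varepsilon_d=\Big(\frac d{Kr}\Big)^{1/100},\quad \rho_d=\varepsilon_dd,\quad \rho_d'=\varepsilon_d^2d,\quad w_d=\rho_d^{2/3},\quad\lambda_d=4\Lambda_d^{21}(\rho'_d)^{1/3}.$$
Then $\rho_d'\ge r^{1/20}\ge\Lambda_d^{100}$, $d/\rho_d'\le M_d$ and $sd\le(\rho_d')^{2/3}$. Also $\Lambda_d\le C\log^3(1/\varepsilon_d)$. Hence, for every fixed $C$,
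$$\sum_d\Lambda_d^C\varepsilon_d^{1/3}=o(1).\tag{8}$$

**A reference profile.** Run a stationary process of density one from height $-r$ to height $0$, and an independent rotated one from height $r$ down to height $0$. Let $H^*$ be the sum of the resulting increasing and decreasing profiles. Its increments are those of the difference of two independent rate-one Poisson processes.

**Bad events.** For $x\in J\cap w_d\mathbb Z$, let $\mathcal A_{d,x}$ and $\mathcal N_{d,x}$ be the events of §4 for the scales $(\rho_d,d)$, translated to $x$, in the environment $\omega$. Let $\psi_{d,x}$ be $\psi_{d,r}$ translated to $x$ and evaluated in $\omega^s$. It is independent of those two events, because it uses a disjoint region.

By Lemmas 5 and 6 and (8), the probability that $\{\psi_{d,x}=1\}\cap\mathcal A_{d,x}\cap\mathcal N_{d,x}$ occurs for some $d,x$ is at most
$$\sum_d\Lambda_d^C\,(r/\rho_d)^{2/3}(d/r)^{2/3}\varepsilon_d=\sum_d\Lambda_d^C\varepsilon_d^{1/3}=o(1).$$
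Discard this event. There are at most $M_d$ choices of $x$ at scale $d$. So we may also discard, for all $d$ and $x$, the exceptional events of the lemmas used below.

The symmetric difference $\omega\triangle\omega^s$ is Poisson with intensity at most $2s$. The probability that some box $[z-2d_0,z+2d_0]\times[-d_0,d_0]$ with $z\in J$ contains six of its points is at most $Cr^{2/3}(r^{-2/15})^6=o(1)$. Discard this event too.

**Locating the crossings.** Take $z\in\mathcal Z(\omega^s)$, a geodesic that witnesses this, and a scale $d$. Let $u,v$ be the points of the geodesic at heights $-d,d$. Choose $x\in J\cap w_d\mathbb Z$ with $|x-z|\le w_d$.

By Lemma 2(c), $u$ and $v$ lie in the windows that define $\mathcal A_{d,x}$. By Lemma 6(ii), applied to $\omega^s$ with zero noise, $\psi_{d,x}=1$. Since $z$ maximizes $H^s_{u,v}$, the bound (7) for the scales $(\rho_d',d)$ gives
$$H_{u,v}(z')-H_{u,v}(z)\le\lambda_d\qquad(|z'-x|\le d^{2/3}).$$
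Lemma 2(a) gives $|H_{u,v}(z)-H_{u,v}(x)|\le2\Lambda_d^{20}\rho_d^{1/3}$. So $\mathcal A_{d,x}$ holds, and therefore $\mathcal N_{d,x}$ fails.

By Lemma 1, $H_{u,v}$ and $H^*$ then have the same increments on $[x-2w_d,x+2w_d]$. Thus, for every $d$,
$$H^*(z')-H^*(z)\le\lambda_d\qquad(|z'-z|\le w_d).$$
For $d=d_0$ we may replace $\lambda_d$ by $10$, because at most five relevant points have changed.

**Size of the set.** Define
$$f(y)=10+\sum_{d>d_0}\lambda_d\min(1,y/w_{d/2}).$$
We have shown that, with probability $1-o(1)$, the set $\mathcal Z(\omega^s)$ is contained in
$$G^*=\{z\in J:\ H^*(z')-H^*(z)\le f(|z'-z|)\text{ whenever }|z'-z|\le w_r\}.$$
By (8),
$$\int y^{-1/2}df(y)=2\sum_{d>d_0}\lambda_dw_{d/2}^{-1/2}=o(1).$$
Lemma 4, applied on both sides of $z$, gives $\mathbb P(z\in G^*)\le C/w_r$. Hence $\mathbb E|G^*|\le CK^{1/150}$.

Put $G=G^*$ if $|G^*|\le K$, and $G=\emptyset$ otherwise. This set also depends on the two initial conditions that define $H^*$, which are independent of $(\omega,\omega^s)$. By Fubini's theorem we can fix their values and keep the failure probability $o(1)$. ∎

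We return to the square $[0,n]^2$. Let $\rho\ge K^2$ be such that $n/\rho$ is an integer at most $M$. We use the following terms.

- The *corridor* is $\mathcal C=\{0\le y\le n,\ |\xi|\le\Lambda^2n^{2/3}\}$.
- A *row* is a strip $\{i\rho<y\le(i+1)\rho\}$, with $0\le i<n/\rho$.
- A *block* is a part $\{j\rho^{2/3}<\xi\le(j+1)\rho^{2/3}\}$ of a row that meets $\mathcal C$. There are at most $M^2$ blocks.
- A *gap* is the open rectangle spanned by two consecutive points of $\gamma$. Every point $p$ of a gap lies on a geodesic and has $D_pT=1$.

**Lemma 8.** There is $c_1>0$ such that the following hold w.o.p.

**(i)** Every geodesic from $0$ to $(n,n)$ lies in $\mathcal C$, and any two of its points satisfy $|\xi(p)-\xi(q)|\le\Lambda^2\max(\rho/K,|p_2-q_2|)^{2/3}$.

**(ii)** Each row contains at most $3\rho$ points of $\gamma$, and at least $\rho/2$ gaps with both sides at least $c_1$.

*Proof.* Part (i) is Lemma 2(c). By (i) and Lemma 2(b), each row contains $(2+o(1))\rho$ points of $\gamma$, inside a rectangle whose two sides sum to at most $3\rho$.

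Consider chains that start in $[0,n]^2$ and have $j=\lceil\rho\rceil$ steps $(x_i,y_i)$, with $\sum(x_i+y_i)\le3\rho$ and with $\min(x_i,y_i)<c_1$ for at least half of the steps. Bound the indicator of the first constraint by $e^{3\rho-\sum(x_i+y_i)}$. The expected number of such chains is then at most $n^2e^{3\rho}2^j(2c_1)^{j/2}$. For small $c_1$ this is at most $M^2\rho^2e^{-\rho}=\mathsf{neg}$. ∎

For a block $b$, put $X_b=\mathbf 1\{\gamma\cap b\ne\emptyset\}$ and $m_b^s=P_sX_b$. Let $\sum'$ denote a sum over the blocks outside the first and last rows.

**Proposition 9.** If $0<s\le\rho^{-1/3}/K$, then
$${\sum_b}'\|m_b^s\|^2\le\frac{K^2}{\rho}\,\mathcal I_T(s)+\mathsf{neg}\le\frac{CK^2n^{2/3}}{s\rho}.$$

*Proof.* Fix $b$, and widen it by $\Lambda^2\rho^{2/3}$ on each side to obtain $b^+$. Put $r=\rho/\lceil\Lambda^2\rceil$. Cover each horizontal section of $b^+$ by at most $\Lambda^C$ translates of the interval $J$ of Proposition 7. Let $G_b(\omega)$ be the union of the corresponding sets $G$ over all heights, intersected with $b^+$. Its area is at most $\Lambda^CK\rho$.

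Call a height *bad* if the inclusion of Proposition 7 fails for one of its translates. Each height is bad with probability $o(1)$, by the following quantitative form of that proposition: every error in its proof is $O(K^{-c})$, which survives a union bound over $\Lambda^C$ translates.

Divide the row into $\lceil\Lambda^2\rceil$ height intervals of length $r$. Within each residue class of intervals modulo three, the measures of the bad heights are independent. By Hoeffding's inequality, w.o.p. the bad heights have total measure at most $c_1\rho/4$.

Suppose that $\gamma^s$ meets $b$ and that the conclusions of Lemma 8 hold for $\omega^s$. By (i), each point of a gap of $\gamma^s$ in this row lies in $b^+$ and in the appropriate translate of $\mathcal Z(\omega^s)$. By (ii), the gaps of width at least $c_1$ cover a set of heights of measure at least $c_1\rho/2$. Hence w.o.p.
$$\int_{G_b(\omega)}D_pT(\omega^s)\,dp\ge\tfrac14c_1^2\rho\,X_b(\omega^s).$$

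Condition on $\omega$, square, and apply Cauchy–Schwarz on $G_b(\omega)$. This gives
$$\|m_b^s\|^2\le\frac{\Lambda^CK}{\rho}\int_{b^+}\|P_sD_pT\|^2dp+\mathsf{neg}.$$
Each point lies in at most $\Lambda^C$ of the sets $b^+$. Sum over $b$, and use (4) for the second inequality. ∎

## 6. Decorrelation above the threshold

**Proposition 10.** For $t\le1$ and all sufficiently large $\tau$,
$$\operatorname{Cov}(T,T^t)\le n^{2/3}e^{-c\sqrt{\log\tau}}.$$

*Proof.* Take $M=\tau$, $Q=\lceil e^{\sqrt\Lambda}\rceil$ and $j=\lfloor\sqrt\Lambda/4\rfloor$. Put $\rho_i=nQ^{-2i}$ for $1\le i\le j$. Then $\rho_i\ge n/M\ge M^2$ and $\rho_i^{-1/3}\le t$. By (2), we must bound the total mass of
$$\nu(dS)=e^{-t|S|}\mu_T(dS).$$

**The influence of a block.** Let $b$ be a block of scale $\rho=\rho_i$. Resampling $b$ can change $T$ only if the old or the new chain $\gamma$ meets $b$. So Lemma 2(d) gives
$$|T-E_bT|\le\Lambda^3\rho^{1/3}(X_b+E_bX_b)+e_b,\qquad\|e_b\|=\rho^{1/3}\mathsf{neg}.$$
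For $2s\le t$ and $U$ disjoint from $b$, (F3) therefore gives
$$\begin{aligned}\nu(S\cap b\ne\emptyset,\ S\cap U=\emptyset)&\le\|P_sE_U(T-E_bT)\|^2\\&\le\Lambda^7\rho^{2/3}\big(\|E_Um_b^s\|^2+\mathsf{neg}\big).\end{aligned}\tag{9}$$

**Sets that leave the bulk.** For any region $V$ we have $\mu_T(S\cap V\ne\emptyset)=\|T-E_VT\|^2$. For $V=\mathcal C^c$ this is $n^{2/3}\mathsf{neg}$, by Lemma 8(i) and (F1). For the first or last row of scale $\rho_1$, it is at most $\Lambda^7n^{2/3}Q^{-4/3}$, by Lemma 2(d). From now on we consider only sets $S$ that avoid these regions.

**Sets with an isolated point.** For $2\le i\le j$, call $x\in S$ *$i$-isolated* if no point of $S$ has height distance from $x$ in $(\rho_i,\rho_{i-1}/4]$.

Put $\rho=\rho_i$. If a block $b$ with centre $p$ contains such a point, then $S$ avoids
$$U=\{2\rho<|y-p_2|\le Q^{5/3}\rho\}.$$
Take $s=\rho^{-1/3}/Q$, and let $\Psi$ be the product $\psi_{2\rho,Q\rho}\,\psi_{Q\rho,Q^{5/3}\rho}$ translated to $p$. It depends only on $U$. Its two factors are independent, so $\mathbb E\Psi^2\le\Lambda^CQ^{-10/9}$.

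The scales were chosen so that
$$s\cdot Q\rho=\rho^{2/3},\qquad s\cdot Q^{5/3}\rho=(Q\rho)^{2/3}.$$
By Lemmas 8(i) and 6(ii), w.o.p. $X_b(\omega^s)=1$ implies $\Psi(\omega)=1$. Thus $\|m_b^s(1-\Psi)\|=\mathsf{neg}$. Cauchy–Schwarz for $E_U$ now gives
$$\|E_Um_b^s\|^2\le\mathbb E[\Psi^2]\,\|m_b^s\|^2+\mathsf{neg}.$$
By (9) and Proposition 9, the sets with an $i$-isolated point have $\nu$-mass at most
$$\Lambda^C\rho^{2/3}Q^{-10/9}\,\frac{K^2n^{2/3}}{s\rho}\le K^3Q^{-1/9}n^{2/3}.$$

**Sets with no isolated point.** Suppose that $S$ has no $i$-isolated point for any $2\le i\le j$. Take points of $S$ whose heights differ pairwise by more than $\rho_{i-1}$. Each has a partner at height distance in $(\rho_i,\rho_{i-1}/4]$. Adding the partners gives twice as many points, with heights differing pairwise by more than $\rho_i$.

Starting from one point, we find that $S$ meets at least $2^{j-1}$ blocks of scale $\rho_j$. Apply (9) with $U=\emptyset$ and $s=\rho_j^{-1/3}/K$, and then Proposition 9. These sets have mass at most
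$$2^{1-j}{\sum_b}'\nu(S\cap b\ne\emptyset)\le2^{-j}K^4n^{2/3}.$$

Altogether,
$$n^{-2/3}\operatorname{Cov}(T,T^t)\le2\Lambda^7Q^{-4/3}+jK^3Q^{-1/9}+2^{-j}K^4+\mathsf{neg}.$$
Since $\log K=\Lambda^{1/3}$, this is at most $e^{-c\sqrt\Lambda}$. ∎

## 7. The sharp exponents

We now show that, even conditionally on $\omega$, the chain $\gamma^t$ is spread out at scales above $t^{-3}$.

**Proposition 11.** Let $Y_t=\mathbb E[\,|\gamma\cap\gamma^t|\mid\omega]$. For all $\varepsilon,A>0$ there is $C$ such that, for $t\le1$, $\tau\ge1$ and every event $\mathcal E$,
$$\mathbb E[Y_t;\mathcal E]\le Cn\big(\tau^{-2+\varepsilon}\,\mathbb P(\mathcal E)+\tau^{-A}\big).$$

*Proof.* We have $Y_t\le T$ and $\|T\|\le Cn$, so we may assume that $\tau$ is large. Fix $\beta\in(0,1)$. Take $M=\tau^3$ and $\rho=n/\lceil M^{1-\beta}\rceil$, so that $\rho\ge t^3\rho\ge M^\beta/2$.

Let $b$ be a block with centre $p$, and put $d=\min(p_2,n-p_2)$. We claim that w.o.p.
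$$m_b^t\le M^\beta(\rho/d)^{2/3}.\tag{10}$$

This is trivial if $d<K\rho$. Otherwise put $j=\lfloor\log_K(d/\rho)\rfloor\le\Lambda^{2/3}$. For $1\le i\le j$, let $\psi_i$ be $\psi_{K^{i-1}\rho,K^i\rho}$ translated to $p$. By Lemmas 8(i) and 6(ii) with zero noise, $X_b\le\prod_i\psi_i$ w.o.p. The $\psi_i$ depend on disjoint regions. So
$$m_b^t\le\prod_{i\le j}P_t\psi_i+e_b,\qquad\|e_b\|=\mathsf{neg},$$
and the factors $P_t\psi_i$ are independent.

After an area-preserving scaling, each passage time in Lemma 6(iii) is that of a square whose side $n'\asymp K^i\rho$ satisfies $t(n')^{1/3}\ge M^{\beta/4}$. So Proposition 10 gives
$$\operatorname{Var}(P_t\psi_i)\le K^Ce^{-c\sqrt{\beta\Lambda}}.$$
For each fixed $q\ge2$, this is at most $K^{-q}$ when $M$ is large. Since $0\le P_t\psi_i\le1$,
$$\mathbb E(P_t\psi_i)^q\le2^q\big((\mathbb E\psi_i)^q+\operatorname{Var}(P_t\psi_i)\big)\le(\Lambda^CK^{-2/3})^q.$$
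By independence,
$$\Big\|\prod_{i\le j}P_t\psi_i\Big\|_q\le\Lambda^{Cj}K^{2/3}(\rho/d)^{2/3}\le M^{\beta/2}(\rho/d)^{2/3}.$$
As $q$ is arbitrary, Markov's inequality proves (10).

Now use Lemma 8 and sum over the rows. W.o.p.,
$$Y_t\le\sum_b|\gamma\cap b|\,m_b^t\le CM^\beta\rho\sum_{i\le n/\rho}i^{-2/3}\le nM^{2\beta-2/3}=n\tau^{-2+6\beta}.$$
On the exceptional event, use $Y_t\le T$ and Cauchy–Schwarz. Take $6\beta\le\varepsilon$. ∎

Let $F=\phi(\chi)$, where $\phi$ is 1-Lipschitz. Let $\mathcal E_\phi$ be the event that decreasing $T$ by one changes $F$. A point contributes to (3) only if it lies in $\gamma\cap\gamma^t$ and $\mathcal E_\phi$ holds. Hence
$$e^{-s}\mathcal I_F(s/2)\le n^{-2/3}\,\mathbb E[Y_s;\mathcal E_\phi].$$
Insert Proposition 11 into (2) for $s\le1$, and use the monotonicity of $\mathcal I_F$ for $s>1$. For $t\le1$, $\tau\ge1$, $0<\varepsilon<1$ and every $A$, we obtain
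$$\operatorname{Cov}(F,F^t)\le C_{\varepsilon,A}\big(\tau^{-1+\varepsilon}\,\mathbb P(\mathcal E_\phi)+\tau^{-A}\big).\tag{11}$$

### Proof of Theorem 1

**Upper bounds.** These follow from (11) with $F=\chi$ and from Proposition 11. They are trivial for $\tau\le1$.

**Lower bounds.** By (2), (3) and monotonicity,
$$\operatorname{Cov}(T,T^t)\ge e^{-2}t\,\mathcal I_T(t),\qquad\mathbb E|\gamma\cap\gamma^t|\ge e^{-1}\mathcal I_T(t).$$
Let $\tau$ be large and take $M=\tau^4$. Since $K=\tau^{o(1)}$, it suffices to prove
$$\mathcal I_T(t)\ge K^{-5}n\tau^{-2}.\tag{12}$$

If $t\le K^{-2}$, take $\rho=n/\lceil(K\tau)^3\rceil$. Then Proposition 9 applies with $s=t$. Each row has at most $C\Lambda^2(n/\rho)^{2/3}$ blocks, and by Lemma 8 their values $\mathbb EX_b$ sum to at least $1/2$. By Cauchy–Schwarz,
$${\sum_b}'\|m_b^t\|^2\ge{\sum_b}'(\mathbb EX_b)^2\ge c\Lambda^{-2}(n/\rho)^{1/3}.$$
Proposition 9 now gives (12).

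If $t>K^{-2}$, then Lemma 8 with $\rho=n$ gives $\int_{\mathcal C}\mathbb ED_pT\,dp\ge cn$. Hence
$$\mathcal I_T(t)\ge\int_{\mathcal C}(\mathbb ED_pT)^2dp\ge c\Lambda^{-2}n^{1/3},$$
which again gives (12).

For bounded $\tau$ and large $n$, use the monotonicity in $t$ of the covariance and of $\mathcal I_T$. For bounded $n$, use (2), (3) and $\mathcal I_T\ge\int(\mathbb ED_pT)^2dp\ge c$.

**Independence.** If $\tau\to\infty$, then (5) gives $\operatorname{Var}(P_t\phi(\chi))\to0$ for every Lipschitz $\phi$. So $\chi^t$ is asymptotically independent of the entire configuration $\omega$. If $\tau$ is bounded along a subsequence, the correlation is bounded below there. Fourth moments are bounded, so no limit along that subsequence is independent. ∎

The same use of (5) applies to Lipschitz functions of finitely many rescaled passage times with areas of order $n^2$. So when $\tau\to\infty$, the passage time fields at times $0$ and $t$ are asymptotically independent in finite-dimensional distributions. This answers the Poissonian counterpart of [Bh, Question 4].

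## 8. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Put $n=\sqrt N$ and $e^{-t}=1-k/N$. Then $t\le1$ and $\tau\asymp\kappa$.

Take three independent sequences of uniform points in $[0,n]^2$, for the common, old and new points. Initial segments of lengths $N-k,k,k$ produce $(L_N,L_N')$. Initial segments of independent Poisson lengths with these means produce $(T,T^t)$.

Condition on the lengths. The union of the configurations that define $L_N$ and $T$ consists of $N'\ge N$ exchangeable points. Each configuration is obtained from the union by deleting at most $J$ points, where $\mathbb EJ^2\le CN$. Given the size $L_{N'}$ of a longest chain in the union, the number of deleted points on that chain is hypergeometric, with mean at most $JL_{N'}/N'$. A hypergeometric variable with mean $m$ has second moment at most $m+m^2$, and $\mathbb E[L_{N'}^2\mid N']\le CN'$. Hence
$$\|L_N-T\|\le C,\qquad\|L_N'-T^t\|\le C.$$
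The two correlations therefore differ by $O(N^{-1/6})$, and the normalized pairs have the same limit laws. Apply Theorem 1, noting that $N^{-1/6}\le C/(1+\kappa)$. ∎

### Proof of Theorem 3

Put $x_\beta=(\frac34\beta\log\ell)^{2/3}$. By (F1), for each fixed $\beta>0$,
$$\mathbb P(\chi\ge x_\beta+O(1))=\ell^{-\beta+o(1)}.$$
Fix $0<\varepsilon<\eta<1$.

For the upper bound, divide the time interval into $\lceil\ell^{1+\varepsilon}\rceil$ equal pieces. By Lemma 3 with $M=\ell$, w.o.p. $\chi^t$ varies by at most one on every piece. A union bound gives
$$\mathbb P(\max_t\chi^t>x_{1+\eta}+1)\le\ell^{\varepsilon-\eta+o(1)}\to0.$$

For the lower bound, put
$$F=\min\{1,(\chi-x_{1-\eta})_+\},\qquad\Sigma=\sum_{1\le i\le\ell}F^{\,in^{-1/3}}.$$
Then $\mathbb EF=\ell^{-1+\eta+o(1)}$ and $\mathbb P(\mathcal E_\phi)\le\ell^{-1+\eta+o(1)}$. For index differences at most $\ell^\varepsilon$, bound the covariance by $\mathbb EF$. For larger differences, use (11) with $A=2/\varepsilon$. This gives
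$$\mathbb E\Sigma=\ell^{\eta+o(1)},\qquad\operatorname{Var}\Sigma\le\ell^{\eta+\varepsilon+o(1)}.$$
By Chebyshev's inequality, $\Sigma>0$ with probability tending to one. On that event, $\max_t\chi^t>x_{1-\eta}$. Now let $\eta\downarrow0$.

For the minimum, repeat the argument with $-\chi$ and $x_\beta=(12\beta\log\ell)^{1/3}$. ∎
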